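\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[round]{natbib}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{cond}[thm]{Condition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\EV}{\mathrm{E}}
\renewcommand{\Pr}{\mathrm{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
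\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\1}{\boldsymbol{1}}

\title{Power-law tails for polymers in stochastic Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Balkovsky, Fouxon and Lebedev predicted that below the coil--stretch transition, the elongation of a polymer in a random flow has a power-law tail, with an index determined by the large deviations of the stretching rate. We prove this for a Hookean dumbbell carried by the two-dimensional stochastic Navier--Stokes equations, at every viscosity and with as few as four forced modes. The tail is asymptotic to a positive multiple of a pure power, and there is no stationary law at or above the transition. The main step is to show that the twisted transition operators of the flow are compact for all complex values of the twist. It follows that the generalized Lyapunov exponent is analytic and strictly convex on the whole real line. We also identify the limit law of the fluid and the polymer before and after an extreme elongation.
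\end{abstract}

\section{Introduction}
\label{S:intro}

Let $\omega_t$ be the vorticity of an incompressible fluid on $\TT^2=\RR^2/(2\pi\ZZ)^2$, and let $X_t\in\TT^2$ and $R_t\in\RR^2$ be the position and the end-to-end vector of a polymer suspended in it. They evolve according to
\begin{gather}
\dd\omega_t=(\nu\Delta\omega_t-u_t\cdot\nabla\omega_t)\,\dd t+\sum_{k\in\cZ}q_ke_k\,\dd W^k_t,\qquad u_t=\cK\omega_t, \label{E:NS}\\
\dd X_t=u_t(X_t)\,\dd t,\qquad \dd R_t=\bigl(\nabla u_t(X_t)R_t-R_t/\tau\bigr)\,\dd t+\sqrt{2/\tau}\,\dd\beta_t, \label{E:poly}
\end{gather}
where
\begin{enumerate}[(i)]
\item $\nu>0$ is the viscosity, $\tau>0$ is the relaxation time of the polymer, and $\cK=\nabla^\perp\Delta^{-1}$;
\item $\cZ=-\cZ$ is a finite subset of $\ZZ^2\setminus\{0\}$, the $q_k$ are nonzero reals, and $e_k,e_{-k}$ are the functions $\sin(k\cdot x),\cos(k\cdot x)$, with one $k$ chosen from each pair $\pm k$;
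\item $W=(W^k)_{k\in\cZ}$ and $\beta$ are independent standard Brownian motions in $\RR^{\cZ}$ and $\RR^2$.
\end{enumerate}
Equation \eqref{E:poly} is the Hookean dumbbell model. The polymer is passive: it does not act on the fluid.

This paper is about the tail of the stationary law of $R_t$. Let $J_t$ be the Jacobian matrix of the flow along the trajectory, so that $\dot J_t=\nabla u_t(X_t)J_t$ and $J_0=I$. For a unit vector $\theta$, put
\[
\lambda=\lim_{n\to\infty}\frac1n\log\norm{J_n},\qquad \Lambda(p)=\lim_{n\to\infty}\frac1n\log\EV|J_n\theta|^p .
\]
By the criterion of \citet{Lu73}, polymers stay coiled if $\lambda\tau<1$ and are stretched otherwise. \citet{BFL00} argued that in the coiled regime
\begin{equation}
\label{E:BFL}
\Pr(|R_0|>r)\sim c\,r^{-\alpha},\quad r\to\infty,\qquad\text{where $\alpha>0$ solves }\Lambda(\alpha)=\alpha/\tau .
\end{equation}
Their argument postulates a smooth rate function for the finite-time stretching rates and then makes a saddle-point approximation.

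Power laws of this kind have been computed for prescribed velocity fields that are white in time \citep{Ch00,CMV05} or renewed at fixed times \citep{MV11}. \citet{FT24} obtain one rigorously in a scaling limit of white-in-time fields. For independent matrices, the underlying mathematical result is the theorem of \citet{Ke73}; see also \citet{Go91} and \citet{GLP16}. Scalar recursions driven by a Harris chain are treated in \citet{Ro07} and \citet{Co09}. For the stochastic Navier--Stokes equations, \citet{BBPS22a,BBPS22b} proved that $\lambda>0$ and developed the spectral theory behind $\Lambda(p)$ for $p$ near zero, assuming that all high modes are forced. \citet{CR24} extended the resulting mixing theorem to finitely many forced modes.

These results do not give \eqref{E:BFL} for the system \eqref{E:NS}--\eqref{E:poly}, and we know of no proof for a velocity field solving the Navier--Stokes equations. There are two obstacles. The index $\alpha$ takes every positive value as $\tau$ varies, so a perturbation from $p=0$ is not enough. Moreover, the matrices are driven by an infinite-dimensional process with finite-dimensional noise, for which no minorization condition is available.

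Our main result, Theorem~\ref{T:tail}, is that \eqref{E:BFL} holds with $0<c<\infty$ for all $\nu>0$ and all $\tau<1/\lambda$. The only assumption is the condition on $\cZ$ under which \citet{HM06} proved unique ergodicity. Both obstacles are removed by showing that the twisted transition operators are compact. The proof of compactness uses only a qualitative form of hypoellipticity and needs no estimate on the Malliavin matrix.

Section~\ref{S:proj} collects moment, support and nondegeneracy properties of the flow. Compactness is proved in Section~\ref{S:op}, and $\Lambda$ is studied in Section~\ref{S:Lambda}. Section~\ref{S:tail} contains the main result. Section~\ref{S:chain} describes the past and the future of an extreme elongation, and Section~\ref{S:ex} gives two examples.

We use the following notation. The Sobolev space $H^s$ of mean-zero functions on $\TT^2$ has norm $\norm{\omega}_s=\norm{(-\Delta)^{s/2}\omega}_{L^2}$, and $\norm{\omega}=\norm{\omega}_0$. We put $B(a,b)=\cK a\cdot\nabla b$, $\tilde B(a,b)=B(a,b)+B(b,a)$ and $Qw=\sum_k q_kw^ke_k$. Trigonometric polynomials are real and have mean zero. The supremum of the operator norm of $\nabla u(x)$ is $\norm{\nabla u}_\infty$. The letter $n$ denotes an integer, and $C$ is a finite constant that may change from line to line.

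\section{The projective process}
\label{S:proj}

The following condition is in force throughout.

\begin{cond}
\label{C:Z}
The set $\cZ$ generates the group $\ZZ^2$ and contains two vectors of different lengths.
\end{cond}

Under Condition~\ref{C:Z}, equation \eqref{E:NS} has a unique invariant law $\pi$. Moreover, every element of $\ZZ^2\setminus\{0\}$ can be reached from $\cZ$ by steps $j\mapsto j+k$ in which $k\in\cZ$, $j^\perp\cdot k\neq0$ and $|j|\ne|k|$. For both facts see \citet[Theorem~2.1 and Section~4]{HM06}. Up to sign,
\[
\tilde B(e^{ij\cdot x},e^{ik\cdot x})=(j^\perp\cdot k)(|j|^{-2}-|k|^{-2})\,e^{i(j+k)\cdot x}.
\]
This gives the following \emph{saturation property}. If a linear space $\FF$ contains $e_k$ for $k\in\cZ$, and contains $\tilde B(e_j,e_k)$ whenever $e_j\in\FF$ and $k\in\cZ$, then $\FF$ contains all trigonometric polynomials.

Let $\EE=H^3\times\TT^2\times\mathbb{S}^1$, with tangent space $\cT=H^3\times\RR^3$. For an initial state $y=(\omega,x,\theta)\in\EE$, put
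\[
\Theta_t=J_t\theta/|J_t\theta|,\qquad S_t=\log|J_t\theta|,\qquad Y_t=(\omega_t,X_t,\Theta_t).
\]
Then
\begin{equation}
\label{E:proj}
\dot\Theta_t=\bigl(\Theta_t^\perp\cdot\nabla u_t(X_t)\Theta_t\bigr)\Theta_t^\perp,\qquad \dot S_t=\Theta_t\cdot\nabla u_t(X_t)\Theta_t .
\end{equation}
The Markov process $\{Y_t\}$ is the \emph{projective process}, and $\Pr_y$ denotes its law. The sets $K_L=\{y\in\EE:\norm{\omega}_4\le L\}$ are compact.

We recall some standard facts; see \citet[Chapter~2]{KS12}. The noise is additive, so \eqref{E:NS} can be solved with $W$ replaced by any continuous path $w$ with $w_0=0$. The solution in $C([0,T];H^3)$ is a $C^1$ function of $(\omega_0,w)$. For $t>0$, the path $\omega_t$ is continuous, and $\omega_t-Qw_t$ is continuously differentiable, in every $H^s$. The map $(\omega,x)\mapsto\nabla\cK\omega(x)$ is $C^1$ on $H^3\times\TT^2$, so $(Y_t,S_t)$ is a $C^1$ function of $(y,w)$ as well.

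We use two sets of known estimates. By \citet[Lemma~4.10]{HM06}, there is $\eta_0>0$ such that for $0<\eta\le\eta_0$ and $t\le1$,
\begin{equation}
\label{E:exp}
\EV_y e^{\eta\norm{\omega_t}^2}\le C\exp\bigl(\eta e^{-\nu t}\norm{\omega}^2\bigr),\qquad
\EV_y\exp\Bigl(\eta\nu\int_0^1\norm{\omega_s}_1^2\,\dd s\Bigr)\le Ce^{\eta\norm{\omega}^2}.
\end{equation}
By the higher-order energy estimates \citep[Section~2.4]{KS12}, for every $q\ge1$ there are $C$ and $N$ such that
\begin{equation}
\label{E:sob}
\EV_y\sup_{t\le1}\bigl(t^3\norm{\omega_t}_4\bigr)^q\le C(1+\norm{\omega})^N,\qquad
\EV_y\sup_{t\le1}\norm{\omega_t}_3^q\le C(1+\norm{\omega}_3)^N .
\end{equation}

Let $\cH$ be the Cameron--Martin space of $W$. Let $D_t-1$ be the norm of the derivative of $(y,w)\mapsto(Y_t,S_t)$, restricted to $\cT\times\cH$. Put
\[
G=\exp\int_0^1\bigl(\norm{\nabla u_t}_\infty+\norm{\omega_t}_1^{4/3}\bigr)\,\dd t .
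\]
Note that $e^{|S_t|}\le G$ for $t\le1$.

\begin{lem}
\label{L:mom}
The moments of $D_{1/2}$ and $D_1$ are bounded on bounded subsets of $\EE$. Furthermore, there is $m\ge1$ such that the function
\[
V(y)=V(\omega)=e^{\eta_0\norm{\omega}^2/4}(1+\norm{\omega}_3)^m
\]
satisfies, for every $q\ge0$ and $t\in\{1/2,1\}$,
\begin{equation}
\label{E:key}
\bigl\|G^qD_t\,V(Y_t)(1+\norm{\omega_t}_4)\bigr\|_{L^2(\Pr_y)}\le C_q\,\frac{V(y)}{1+\norm{\omega}_3},\qquad y\in\EE .
\end{equation}
\end{lem}

\begin{proof}
Split the Fourier series of $\omega$ at frequency $e+\norm{\omega}_2$ and apply the Cauchy--Schwarz inequality to each part. This gives the Brezis--Gallou\"et inequality
\[
\norm{\nabla\cK\omega}_\infty\le C+C\norm{\omega}_1\sqrt{\log(e+\norm{\omega}_2)}.
\]
Since $\int_0^1|\log t|\,\dd t<\infty$, it follows that for all $q,\delta>0$,
\[
q\log G\le\delta\int_0^1\norm{\omega_t}_1^2\,\dd t+C_{q,\delta}\log\Bigl(e+\sup_{t\le1}t^3\norm{\omega_t}_4\Bigr).
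\]
By \eqref{E:exp} and \eqref{E:sob},
\begin{equation}
\label{E:G}
\EV_yG^q\le C_{q,\eta}\,e^{\eta\norm{\omega}^2}\qquad\text{for all }q,\eta>0 .
\end{equation}

The linearized vorticity in a direction $\gamma\in\cH$ solves $\dot\xi=\nu\Delta\xi-\tilde B(\omega_t,\xi)+Q\dot\gamma$. By the Sobolev, interpolation and Young inequalities,
\begin{align*}
|\langle\tilde B(\omega,\xi),\xi\rangle|&\le C\norm{\omega}_1\norm{\xi}^{3/2}\norm{\xi}_1^{1/2}\le\nu\norm{\xi}_1^2+C\norm{\omega}_1^{4/3}\norm{\xi}^2,\\
|\langle\tilde B(\omega,\xi),\xi\rangle_3|&\le C\norm{\omega}_3\norm{\xi}^{1/4}\norm{\xi}_4^{7/4}\le\nu\norm{\xi}_4^2+C\norm{\omega}_3^{8}\norm{\xi}^2 .
\end{align*}
Apply Gronwall's lemma to $\norm{\xi}^2$, then to $\norm{\xi}_3^2$, and then to the linearizations of $X$, $\Theta$ and $S$, in this order. In the last three equations the diagonal coefficients are $O(\norm{\nabla u_t}_\infty)$ and the others are $O(1+\norm{\omega_t}_3)$. We obtain
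\[
D_t\le C\,G^C\Bigl(1+\sup_{s\le1}\norm{\omega_s}_3\Bigr)^C .
\]
This proves the first claim. It also gives an $m\geq1$ such that for every $\eta>0$,
\[
\norm{D_t}_{L^8(\Pr_y)}\le C_\eta\,e^{\eta\norm{\omega}^2}(1+\norm{\omega}_3)^{m-1}.
\]

Now apply H\"older's inequality with $e^{\eta_0\norm{\omega_t}^2/4}$ in $L^4$, with $D_t$ in $L^8$, and with $G^q$ and $(1+\norm{\omega_t}_4)^{m+1}$ in $L^{16}$. The left-hand side of \eqref{E:key} is at most
\[
C\exp\bigl((\eta_0e^{-\nu/2}/4+3\eta)\norm{\omega}^2\bigr)(1+\norm{\omega}_3)^{m-1}.
\]
It remains to take $\eta$ small.
\end{proof}

By \eqref{E:key} and Markov's inequality, for every $b$ there is $L=L(b)$ such that
\begin{equation}
\label{E:tight}
\Pr_y\bigl(Y_1\in K_L,\ |S_1|\le L\bigr)\ge1/2\qquad\text{whenever }\norm{\omega}_3\le b .
\end{equation}

The next proof follows the saturation method of \citet{AS06}, in the scaling form of \citet{GHM18}. What we need in addition is that the controls hardly move the particle; compare \citet{Ne15}.

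\begin{lem}
\label{L:supp}
For every $y\in\EE$, the law of $(Y_1,S_1)$ under $\Pr_y$ has support $\EE\times\RR$.
\end{lem}

\begin{proof}
\emph{Changing the vorticity.} Call a trigonometric polynomial $e$ \emph{free} if for all $\omega_0\in H^3$ and $\eps>0$ there are $T\le\eps$ and a path $w$ with
\[
\norm{\omega_T-\omega_0-e}_3<\eps,\qquad\int_0^T\norm{\omega_t}_3\,\dd t<\eps .
\]
Sums of free elements are free, by concatenation. Hence the set $\FF$ of those $e$ whose real multiples are all free is a linear space.

If $e$ is in the range of $Q$, take $Qw_t=te/T$. In Duhamel's formula, the nonlinear term is $O(\sqrt T\sup_{t\le T}\norm{\omega_t}_3^2)$ in $H^3$. So $\omega_t$ stays bounded and $\omega_T\to\omega_0+e$ as $T\to0$. Thus $e_k\in\FF$ for $k\in\cZ$.

Next we show that $-B(e,e)$ is free for every $e\in\FF$. After waiting for a short time with $w=0$, we may assume that $\omega_0\in H^4$. Let $ae+v_t$ be the unforced solution starting from $ae+\omega_0$, where $a\ge1$. Then
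\[
\dot v=\nu\Delta v+a\nu\Delta e-a^2B(e,e)-a\tilde B(e,v)-B(v,v).
\]
The commutator estimate $|\langle B(f,v),v\rangle_4|\le C\norm{f}_4\norm{v}_4^2$ gives
\[
\frac{\dd}{\dd t}\norm{v}_4\le C\bigl(a^2+a\norm{v}_4+\norm{v}_4^2\bigr).
\]
Therefore $\norm{v_t}_4$ is bounded on $[0,a^{-2}]$, uniformly for large $a$. Integrating the equation gives $v_{a^{-2}}=\omega_0-B(e,e)+O(1/a)$ in $H^2$. By interpolation, the error tends to zero in $H^3$ too. Also, $\int_0^{a^{-2}}\norm{ae+v_t}_3\,\dd t=O(1/a)$.

Fix a large $a$. Add $ae$ with sufficient accuracy, wait for a time $a^{-2}$, and add $-ae$. By continuous dependence on the initial condition, $-B(e,e)$ is free.

Since $B(e_j+se_k,e_j+se_k)=s\tilde B(e_j,e_k)$ for all real $s$, the saturation property applies. Hence every trigonometric polynomial is free.

\emph{Moving the particle.} Let $k\in\cZ$, let $g$ be a linear combination of $\sin$ and $\cos$, and let $\rho$ be a smooth function with integral one, supported in a given time interval. The shear flow $u_t(x)=\rho(t)g(k\cdot x)k^\perp$ has no nonlinear term, so it solves \eqref{E:NS} for a suitable $w$. It starts and ends at rest, and its flow map is $x\mapsto x+g(k\cdot x)k^\perp$.

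The values of $g$ and $g'$ at the particle can be prescribed. So we can translate the particle along $k^\perp$ with Jacobian $I$, or keep it fixed with Jacobian $I+s\,k^\perp k^{\mathsf T}$ for any $s\in\RR$. For two linearly independent $k\in\cZ$, these matrices generate $\mathrm{SL}_2(\RR)$. Thus, going from rest to rest in time $1/3$, we can produce any position and any Jacobian in $\mathrm{SL}_2(\RR)$.

\emph{Conclusion.} Fix a target in $\EE\times\RR$ and choose three paths in the following order. The last path takes the zero vorticity close to the target vorticity in a time $T\le1/3$, and hardly changes $X$ and $J$. The middle path lasts for a time $1/3$ and takes $(0,x,\theta)$ to rest, with the target values of $X$, $\Theta$ and $S$. The first path brings $\omega$ very close to zero in a time at most $1/3$, hardly changing $X$ and $J$, and then waits until time $2/3-T$. By continuity, the concatenation ends as close to the target as we wish. The lemma follows because Wiener measure has full support.
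\end{proof}

The last lemma of this section is a qualitative H\"ormander property. The argument is that of \citet{MP06}, with the particle coordinates added. Quantitative results of this type are proved in \citet{CR24}.

\begin{lem}
\label{L:dense}
Fix $y\in\EE$. Let $\cJ:\cT\to\cT$ and $\cA:\cH\to\cT$ be the derivatives of $Y_{1/2}$ with respect to $y$ and $w$. Almost surely, $\cJ$ is compact and $\cA$ has dense range.
\end{lem}

\begin{proof}
Put $T=1/2$. The linearized system for $(\xi,\zeta)\in H^3\times\RR^3$ has the form
\[
\dot\xi=\nu\Delta\xi-\tilde B(\omega_s,\xi),\qquad\dot\zeta=\Gamma_s\zeta+\Xi_s\xi,
\]
where $\Gamma_s$ is a continuous matrix-valued function and
\[
\Xi_s\xi=\bigl(\cK\xi(X_s),\ \Theta_s^\perp\cdot\nabla\cK\xi(X_s)\Theta_s\bigr).
\]
The shear flows in the previous proof show that $\Xi_s$ maps the trigonometric polynomials onto $\RR^3$. Since $\tilde B(\omega_s,\xi_s)$ is bounded in $H^2$, Duhamel's formula shows that $\xi_0\mapsto\xi_T$ is bounded from $H^3$ to $H^{7/2}$. Hence $\cJ$ is compact.

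Let $\cJ_{s,T}$ be the propagator of the linearized system, so that $\cA\gamma=\int_0^T\cJ_{s,T}(Q\dot\gamma_s,0)\,\dd s$. We work on the event that, for every rational $s$, every point of $\RR^\cZ$ is a limit point of $(W_{s+\delta}-W_s)/\sqrt\delta$ as $\delta\downarrow0$. By Blumenthal's zero--one law, this event has probability one.

Suppose that $\ell\in\cT^*$ vanishes on the range of $\cA$. Write $\ell\circ\cJ_{s,T}=(\psi_s,\chi_s)\in(H^3)^*\times\RR^3$. Then $\dot\chi_s=-\Gamma_s^{\mathsf T}\chi_s$, and for $e\in H^5$ and $0<s<T$,
\begin{equation}
\label{E:adj}
-\frac{\dd}{\dd s}\psi_s(e)=\nu\psi_s(\Delta e)-\psi_s\bigl(\tilde B(\omega_s,e)\bigr)+\chi_s\cdot\Xi_se .
\end{equation}
In particular, $\psi_s$ is locally Lipschitz on $(0,T)$ as a function with values in $(H^5)^*$.

Let $\FF$ be the space of trigonometric polynomials $e$ with $\psi_s(e)=0$ for all $s\in(0,T)$. It contains $e_k$ for $k\in\cZ$. For $e\in\FF$, substitute $\omega_s=(\omega_s-QW_s)+QW_s$ in \eqref{E:adj}. This gives
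\[
\sum_{k\in\cZ}b_k(s)W^k_s=a(s),\qquad b_k(s)=q_k\,\psi_s\bigl(\tilde B(e_k,e)\bigr),
\]
where $a$ and $b=(b_k)$ are locally Lipschitz. Therefore $b(s)\cdot(W_{s+\delta}-W_s)=O(\delta)$. So $b(s)=0$ for rational $s$, and then for all $s$.

By saturation, $\psi_s=0$. Equation \eqref{E:adj} and the surjectivity of $\Xi_s$ now give $\chi_s=0$. Letting $s\uparrow T$ yields $\ell=0$.
\end{proof}

\section{Twisted transition operators}
\label{S:op}

Let $\BB$ be the Banach space of $C^1$ functions $f:\EE\to\CC$ for which
\[
\norm{f}_\BB=\sup_{y\in\EE}\frac{|f(y)|+|Df(y)|}{V(y)}<\infty .
\]
For $z\in\CC$ and $t\in\{1/2,1\}$, define
\[
P_{z,t}f(y)=\EV_y\bigl[e^{zS_t}f(Y_t)\bigr],\qquad P_z=P_{z,1}.
\]
By \eqref{E:key}, the $y$-derivative of the integrand is locally bounded in $L^2$. It is also pathwise continuous in $y$. We may therefore differentiate under the expectation, and $P_{z,t}$ is a bounded operator on $\BB$. Since $|S_t|^n\le n!\,q^{-n}G^q$ for every $q>0$, the power series of $z\mapsto P_{z,t}$ converges in operator norm on all of $\CC$. By the Markov property,
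\[
P_z=P_{z,1/2}^2,\qquad P_z^nf(y)=\EV_y\bigl[e^{zS_n}f(Y_n)\bigr].
\]

\begin{thm}
\label{T:compact}
For every $z\in\CC$, the operator $P_z$ is compact on $\BB$.
\end{thm}

The proof compensates a variation of the initial condition by a variation of the noise, as in \citet{HM06}. For Feynman--Kac semigroups this was done by \citet{NPX23}. The use of a dense range in place of quantitative bounds appears, for bounded noise, in \citet{KNS20}. Here we make the compensating variation a smooth cylindrical functional, so that the integration by parts requires no further estimate.

\begin{proof}
Write $P=P_{z,1/2}$, $q=|z|$ and $(Y,S,D)=(Y_{1/2},S_{1/2},D_{1/2})$. Constants may depend on $z$.

\emph{Reduction to a compact set.} For $g\in\BB$,
\[
|Pg(y)|+|D(Pg)(y)|\le C\,\EV_y\bigl[G^qD\,(|g|+|Dg|)(Y)\bigr].
\]
Split the expectation according to whether $Y\in K_L$ and use \eqref{E:key}. With $C$ independent of $L$, we get
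\begin{equation}
\label{E:step1}
\norm{Pg}_\BB\le\frac CL\norm{g}_\BB+C\sup_{K_L}(|g|+|Dg|).
\end{equation}

\emph{Choice of the variation.} Fix $y_0\in\EE$ and $\delta>0$. Let $T_1,T_2,\ldots$ be dense in the space of finite-rank operators from $\cT$ to $\cH$. A compact operator on $\cT$ is a norm limit of finite-rank operators. So by Lemma~\ref{L:dense}, $\inf_j\norm{\cJ-\cA T_j}=0$ almost surely at $y_0$.

Let $\Omega_j$ be the set of noise paths for which $j$ is the first index with $\norm{\cJ-\cA T_j}<\delta/2$. For $n$ large,
\[
\Bigl\|\cJ-\sum_{j\le n}\1_{\Omega_j}\cA T_j\Bigr\|_{L^2(\Pr_{y_0})}<\delta .
\]
Approximate $\1_{\Omega_j}$ in $L^4$ by a bounded smooth function $\varphi_j$ of finitely many values of $W$, with bounded derivatives. Since $\norm{\cA}\in L^4$, we can arrange that
\begin{equation}
\label{E:approx}
\Bigl\|\cJ-\sum_{j\le n}\varphi_j\cA T_j\Bigr\|_{L^2(\Pr_y)}<\delta
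\end{equation}
at $y=y_0$. The operators $\cJ$ and $\cA$ are pathwise continuous in $y$ and locally bounded in $L^4$. Hence \eqref{E:approx} holds, with the same $\varphi_j$, on a bounded neighbourhood $U$ of $y_0$.

\emph{Integration by parts.} Let $y\in U$, let $\xi\in\cT$ be a unit vector, and put $\gamma_j=T_j\xi$. Then
\begin{align*}
D(Pf)(y)\xi={}&\EV_y\bigl[ze^{zS}f(Y)\,\partial_\xi S\bigr]+\EV_y\Bigl[e^{zS}Df(Y)\Bigl(\cJ-\sum_{j\le n}\varphi_j\cA T_j\Bigr)\xi\Bigr]\\
&+\sum_{j\le n}\EV_y\bigl[\varphi_je^{zS}\,\partial_{\gamma_j}\{f(Y)\}\bigr].
\end{align*}
By \eqref{E:key} and \eqref{E:approx}, the second term has modulus at most $C\delta V(y)\norm{f}_\BB$, with $C$ independent of $y_0$ and $\delta$. Gaussian integration by parts in the deterministic direction $\gamma_j$ turns the $j$th summand of the third term into
\[
\EV_y\Bigl[e^{zS}f(Y)\Bigl(\varphi_j\int\dot\gamma_j\cdot\dd W-\partial_{\gamma_j}\varphi_j-z\varphi_j\,\partial_{\gamma_j}S\Bigr)\Bigr].
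\]
This is permitted because $\varphi_je^{zS}f(Y)$ is $C^1$ in $w$, and both this function and its derivative along $\gamma_j$ are in $L^2$. Consequently, for $y\in U$,
\[
|Pf(y)|+|D(Pf)(y)|\le C\delta V(y)\norm{f}_\BB+C_{U,\delta}\,\norm{G^qD\cdot f(Y)}_{L^2(\Pr_y)} .
\]
By \eqref{E:key}, the last norm is at most $CV(y)(\sup_{K_{L'}}|f|+\norm{f}_\BB/L')$ for every $L'$.

\emph{Conclusion.} Let $\eps>0$. Apply \eqref{E:step1} to $g=Pf$ with $L$ large. Then choose $\delta$ small, cover $K_L$ by finitely many sets $U$, and finally choose $L'$ large. We arrive at
\[
\norm{P_zf}_\BB\le\eps\norm{f}_\BB+C_\eps\sup_{K_{L'}}|f| .
\]
By the Arzel\`a--Ascoli theorem, every bounded sequence in $\BB$ has a subsequence that converges uniformly on each $K_{L'}$. By the last display, the image of this subsequence under $P_z$ is Cauchy.
\end{proof}

\section{The generalized Lyapunov exponent}
\label{S:Lambda}

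For real $p$, we now define $e^{\Lambda(p)}$ to be the spectral radius of $P_p$. Part (ii) of the next proposition, with $f=1$, shows that this agrees with the definition in Section~\ref{S:intro}.

\begin{prop}
\label{P:PF}
Let $p\in\RR$. Then $\Lambda(p)$ is finite, and there are a strictly positive $h_p\in\BB$ and a probability measure $\mu_p$ with support $\EE$ such that:
\begin{enumerate}[(i)]
\item $P_ph_p=e^{\Lambda(p)}h_p$, $\mu_pP_p=e^{\Lambda(p)}\mu_p$, $\mu_p(h_p)=1$, $\mu_p(V)<\infty$ and $P_p^nV\le Ce^{n\Lambda(p)}V$;
\item $e^{\Lambda(p)}$ is an algebraically simple eigenvalue, all other eigenvalues have smaller modulus, and $e^{-n\Lambda(p)}P_p^nf\to\mu_p(f)h_p$ in $\BB$ for every $f\in\BB$;
\item if $\Re z=p$ and $\Im z\neq0$, then the spectral radius of $P_z$ is less than $e^{\Lambda(p)}$.
\end{enumerate}
Moreover, $\Lambda(p)/|p|\to\infty$ as $|p|\to\infty$.
\end{prop}

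\begin{proof}
\emph{A lower bound.} Let $U=\{\norm{\omega}_3<1\}$ and let $L=L(1)$ be as in \eqref{E:tight}. For $a\in\RR$, the function $y\mapsto\Pr_y(Y_1\in U,\,|S_1-a|<1)$ is lower semicontinuous. It is positive by Lemma~\ref{L:supp}, so it is at least $2c_a>0$ on $K_L$. Hence $P_p^2\1_U\ge c_ae^{pa-|p|(L+1)}\1_U$. Iterating gives
\[
2\Lambda(p)\ge pa-|p|(L+1)+\log c_a .
\]
Since $a$ is arbitrary, $\Lambda$ is finite and superlinear.

\emph{Proof of (i).} Write $P=P_p$ and $r=e^{\Lambda(p)}$. The cone of nonnegative functions is closed. It generates the real part of $\BB$, because $\sqrt{1+f^2}\pm f\in\BB$ for real $f\in\BB$. The Krein--Rutman theorem states that if a compact operator preserves such a cone and has spectral radius $r>0$, then $r$ has an eigenvector $h$ in the cone \citep[Theorem~19.2]{De85}.

By Lemma~\ref{L:supp}, $h=Ph/r$ is positive everywhere. By \eqref{E:tight}, it is bounded away from zero on bounded sets. By \eqref{E:key}, $PV\le CV/(1+\norm{\omega}_3)$, and therefore $PV\le rV/2+Ch$. Iterating gives $r^{-n}P^nV\le V+Ch\le CV$.

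Fix $y$ and consider the measures $\mu^{(n)}=n^{-1}\sum_{j=1}^nr^{-j}P^j(y,\cdot)$. By the last bound and \eqref{E:key}, the integrals of $V\cdot(1+\norm{\omega}_4)$ against $\mu^{(n)}$ are bounded. So along a subsequence there is a measure $\mu$ such that $\mu^{(n)}(f)\to\mu(f)$ for all continuous $f=O(V)$. We get $\mu(V)<\infty$, $\mu(h)=h(y)>0$ and $\mu P=r\mu$. By Lemma~\ref{L:supp}, $\mu$ has full support. Normalizing $\mu$ and $h$ proves (i).

\emph{Proof of (ii) and (iii).} Let $\Re z=p$, and suppose that $P_zf=\zeta f$ with $f\ne0$ and $|\zeta|\ge r$. Then
\[
|\zeta|\,\mu(|f|)=\mu(|P_zf|)\le\mu(P|f|)=r\,\mu(|f|).
\]
So $|\zeta|=r$, and $|P_zf(y)|=P|f|(y)$ for some $y$. By Lemma~\ref{L:supp} and continuity, all the numbers $e^{is\Im z}f(y')$, with $(y',s)\in\EE\times\RR$, lie on one ray from the origin. This forces $\Im z=0$. It also makes $f$ a multiple of a nonnegative function, so that $\zeta=r$.

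If $Pf=rf$, the same conclusion applies to $f-\mu(f)h$. This function has integral zero, so it vanishes. The equation $(P-r)f=h$ has no solution, as is seen by integrating against $\mu$. Statements (ii) and (iii) now follow from Theorem~\ref{T:compact}.
\end{proof}

For $p=0$ we have $\Lambda(0)=0$ and $h_0=1$, and $\mu_0$ is the unique invariant law of $\{Y_n\}$. By incompressibility, the product of $\pi$ and the uniform law on $\TT^2$ is invariant for $(\omega_t,X_t)$. It is therefore the corresponding marginal of $\mu_0$.

\begin{thm}
\label{T:Lambda}
The function $\Lambda$ is real analytic and strictly convex on $\RR$, and $\Lambda(-2)=\Lambda(0)=0$. Both $\lambda=\Lambda'(0)$ and $\Lambda''(0)$ are positive. For every $y\in\EE$, we have $S_n/n\to\lambda$ and $n^{-1}\log\norm{J_n}\to\lambda$, $\Pr_y$-almost surely.
\end{thm}

The positivity of $\lambda$ is not new; see Section~\ref{S:intro}. The identity $\Lambda(-2)=0$ is classical for volume-preserving stochastic flows \citep{BS88}.

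\begin{proof}
Analyticity follows from the perturbation theory of a simple isolated eigenvalue. Convexity follows from H\"older's inequality. An analytic convex function is either affine or strictly convex, and $\Lambda$ is superlinear, so it is strictly convex.

Since $\det J_n=1$, the average of $|J_n\theta|^{-2}$ over $\theta\in\mathbb{S}^1$ equals one. Proposition~\ref{P:PF}(ii) then gives $\Lambda(-2)=0$, and strict convexity gives $\Lambda'(0)>0$.

The bound $\EV_ye^{pS_n}\le CV(y)e^{n\Lambda(p)}$ for small $|p|$, Markov's inequality and the Borel--Cantelli lemma give $S_n/n\to\Lambda'(0)$. Applying this to two orthogonal vectors $\theta$ gives the limit for $\norm{J_n}$.

By \eqref{E:key}, $P_0(V^2)\le V^2/2+C$, so $\mu_0(V^2)<\infty$. Choose the eigenfunctions analytically near $p=0$, with $h_0=1$, and let $g=\partial_ph_p|_{p=0}\in\BB$. Differentiate the identity $\EV_y[e^{pS_1-\Lambda(p)}h_p(Y_1)]=h_p(y)$ at $p=0$. The first derivative gives $\EV_y[S_1-\lambda+g(Y_1)]=g(y)$. The second, integrated against $\mu_0$, gives
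\[
\Lambda''(0)=\EV_{\mu_0}\bigl[(S_1-\lambda)^2+2(S_1-\lambda)g(Y_1)\bigr]=\int\operatorname{Var}_y\bigl(S_1+g(Y_1)\bigr)\,\mu_0(\dd y).
\]
This is positive by Lemma~\ref{L:supp}.
\end{proof}

\section{The stationary elongation}
\label{S:tail}

In the rest of the paper, $(\omega_t,X_t)$ is stationary and indexed by $t\in\RR$. Let $J_{s,t}$ be the Jacobian matrix from time $s$ to time $t$. At integer times, \eqref{E:poly} becomes
\begin{equation}
\label{E:rec}
R_n=A_nR_{n-1}+N_n,\quad A_n=e^{-1/\tau}J_{n-1,n},\quad N_n=\sqrt{2/\tau}\int_{n-1}^ne^{-(n-s)/\tau}J_{s,n}\,\dd\beta_s .
\end{equation}
Given the flow, the $N_n$ are independent centred Gaussian vectors with positive definite covariance matrices $\Sigma_n$. We have $\norm{A_1}\le G$ and $\norm{\Sigma_1}\le G^2$.

Suppose that $\lambda\tau<1$. The function $p\mapsto\Lambda(p)-p/\tau$ is strictly convex and superlinear, and it vanishes at $0$ with negative slope. It therefore has a unique positive zero $\alpha$, and
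\[
v:=\Lambda'(\alpha)-1/\tau>0 .
\]

\begin{lem}
\label{L:stat}
If $\lambda\tau<1$, then \eqref{E:poly} has a unique stationary solution. It satisfies $\EV[V(\omega_0)|R_0|^p]<\infty$ for $0\le p<\alpha$, and $\EV|R_0|^p=\infty$ for $p>\alpha$.
\end{lem}

\begin{proof}
Let $0<p<\alpha$. By the Markov property at time $-n$, Proposition~\ref{P:PF}(i) and \eqref{E:key},
\[
\EV\bigl[V(\omega_0)\,|A_0\cdots A_{-n+1}N_{-n}|^p\bigr]\le Ce^{n(\Lambda(p)-p/\tau)}\,\EV\bigl[V(\omega_1)|N_1|^p\bigr]\le Ce^{n(\Lambda(p)-p/\tau)} .
\]
These bounds decay geometrically. Hence
\[
R_t=\sqrt{2/\tau}\int_{-\infty}^te^{-(t-s)/\tau}J_{s,t}\,\dd\beta_s
\]
converges and defines a stationary solution with the stated moments. Uniqueness follows because $\norm{A_0\cdots A_{-n}}\to0$ in probability.

Note that $R_0\ne0$ almost surely, and put $Y_0=(\omega_0,X_0,R_0/|R_0|)$. Given the flow and $R_0$, the vector $R_n-A_n\cdots A_1R_0$ is symmetric. So $|R_n|\ge|A_n\cdots A_1R_0|$ with conditional probability at least $1/2$, and
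\[
\EV|R_0|^p=\EV|R_n|^p\ge\tfrac12\,e^{-np/\tau}\,\EV\bigl[|R_0|^p\,P_p^n1(Y_0)\bigr].
\]
For $p>\alpha$, the right-hand side tends to infinity, by Proposition~\ref{P:PF}(ii) and Fatou's lemma.
\end{proof}

We keep the notation $Y_0=(\omega_0,X_0,R_0/|R_0|)$. The proof of the main theorem is a Mellin transform version of implicit renewal theory, as used for independent matrices by \citet{GLP16}.

\begin{thm}
\label{T:tail}
Assume Condition~\ref{C:Z}. Let $\nu>0$ and $0<\tau<1/\lambda$, and let $\alpha$ be the positive solution of $\Lambda(\alpha)=\alpha/\tau$. There is a constant $c\in(0,\infty)$ such that
\begin{equation}
\label{E:main}
\lim_{r\to\infty}r^\alpha\,\EV\bigl[f(Y_0)\1_{\{|R_0|>r\}}\bigr]=c\,\mu_\alpha(f),\qquad f\in\BB .
\end{equation}
In particular, $\Pr(|R_0|>r)\sim c\,r^{-\alpha}$. Conditionally on $|R_0|>r$, the pair $(|R_0|/r,\,Y_0)$ converges in law to the product of the Pareto$(\alpha)$ law and $\mu_\alpha$.
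\end{thm}

\begin{proof}
\emph{An equation for the Mellin transform.} For $f\in\BB$, $\Re z>0$ and $a\in\RR^2$, put
\[
f_z(\omega,x,a)=|a|^zf(\omega,x,a/|a|),\qquad f_z(\omega,x,0)=0 .
\]
By Lemma~\ref{L:stat}, $m_z(f)=\EV f_z(\omega_0,X_0,R_0)$ defines a bounded linear functional on $\BB$, analytic in $z$ for $0<\Re z<\alpha$. By stationarity and the Markov property,
\begin{equation}
\label{E:mellin}
m_z(f)-m_z\bigl(e^{-z/\tau}P_zf\bigr)=b_z(f),
\end{equation}
where
\[
b_z(f)=\EV\bigl[f_z(\omega_1,X_1,A_1R_0+N_1)-f_z(\omega_1,X_1,A_1R_0)\bigr].
\]

Let $\kappa=\min(1,\alpha)/2$ and $p=\Re z\in(\kappa,\alpha+\kappa)$. Locally uniformly in $z$,
\[
|f_z(\omega,x,a+a')-f_z(\omega,x,a)|\le C\norm{f}_\BB V(\omega)\,|a'|^\kappa(|a|+|a'|)^{p-\kappa}.
\]
Indeed, for $|a'|\ge|a|/2$ we bound the two terms separately, and otherwise we use the mean value theorem. Conditioning on the past at time $0$ and applying \eqref{E:key}, we find that the expectation defining $b_z(f)$ converges absolutely, with
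\[
|b_z(f)|\le C\norm{f}_\BB\,\EV\bigl[V(\omega_0)(1+|R_0|^{p-\kappa})\bigr]<\infty .
\]
Thus $z\mapsto b_z\in\BB^*$ is analytic in the larger strip $\kappa<\Re z<\alpha+\kappa$.

\emph{Continuation across $\Re z=\alpha$.} By Proposition~\ref{P:PF}, the spectral radius of $e^{-z/\tau}P_z$ is less than one if $\kappa<\Re z\le\alpha$ and $z\ne\alpha$. So \eqref{E:mellin} gives
\[
m_z(f)=b_z\bigl((I-e^{-z/\tau}P_z)^{-1}f\bigr),\qquad\kappa<\Re z<\alpha,
\]
and the right-hand side is analytic near every point $z\neq\alpha$ of the line $\Re z=\alpha$.

Near $z=\alpha$, the operator $e^{-z/\tau}P_z$ has a simple eigenvalue $1+v(z-\alpha)+O(|z-\alpha|^2)$. The rest of its spectrum stays in a disc of radius less than one. At $z=\alpha$, the eigenprojection is $f\mapsto\mu_\alpha(f)h_\alpha$. Therefore, with
\begin{equation}
\label{E:c}
c=\frac{b_\alpha(h_\alpha)}{\alpha v},
\end{equation}
the function
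\begin{equation}
\label{E:pole}
z\mapsto m_z(f)-\frac{\alpha c\,\mu_\alpha(f)}{\alpha-z}
\end{equation}
extends analytically to a neighbourhood of the line $\Re z=\alpha$. The contribution of the event $\{|R_0|\le1\}$ to $m_z(f)$ is analytic for $\Re z>0$, so it can be discarded.

\emph{Positivity of $c$.} Taking $f=1$ and $z\uparrow\alpha$ shows that $c\ge0$. By Lemma~\ref{L:stat}, the abscissa of convergence of $\EV[|R_0|^z\1_{\{|R_0|>1\}}]$ is exactly $\alpha$. By Landau's theorem, the Laplace transform of a positive measure is singular at its abscissa of convergence \citep[Chapter~II, Theorem~5b]{Wi41}. Hence $c\ne0$.

\emph{The Tauberian step.} We use the Wiener--Ikehara theorem \citep[Chapter~III]{Ko04}. It states that if $F$ is nondecreasing, $\int_0^\infty e^{-\zeta s}\,\dd F(s)$ converges for $\Re\zeta>1$, and this integral minus $a/(\zeta-1)$ extends continuously to $\Re\zeta\ge1$, then $e^{-s}F(s)\to a$.

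Nonnegative functions span $\BB$, so we may assume that $f\ge0$. Take
\[
F(s)=\EV\bigl[|R_0|^{\alpha+1}f(Y_0)\1_{\{1<|R_0|\le e^s\}}\bigr].
\]
By \eqref{E:pole} with $z=\alpha+1-\zeta$, we get $e^{-s}F(s)\to\alpha c\,\mu_\alpha(f)$. Integrating by parts,
\[
\EV\bigl[f(Y_0)\1_{\{|R_0|>r\}}\bigr]=\int_{(\log r,\infty)}e^{-(\alpha+1)s}\,\dd F(s)=\bigl(c\,\mu_\alpha(f)+o(1)\bigr)r^{-\alpha}.
\]
This is \eqref{E:main}. The last assertion follows because bounded $C^1$ functions with bounded derivative determine weak convergence on $\EE$.
\end{proof}

The restriction $\lambda\tau<1$ is sharp.

\begin{prop}
\label{P:stretch}
Let $\lambda\tau\ge1$, and let the increments of $\beta$ after time $0$ be independent of $R_0$ and the flow. Then $|R_n|\to\infty$ in probability. In particular, \eqref{E:NS}--\eqref{E:poly} has no invariant probability measure.
\end{prop}

\begin{proof}
Given the flow and $R_0$, the vector $R_n$ is Gaussian with covariance matrix
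\[
C_n=\sum_{j=1}^n(A_n\cdots A_{j+1})\,\Sigma_j\,(A_n\cdots A_{j+1})^{\mathsf T}.
\]
It suffices to show that $\operatorname{tr}C_n\to\infty$ in probability.

Extend $(\omega_n,X_n)$ to a two-sided stationary projective chain $(\omega_n,X_n,\Theta_n)$ with marginal $\mu_0$. Put $a_n=|A_n\Theta_{n-1}|^2$, and let $\sigma_n>0$ be the smallest eigenvalue of $\Sigma_n$. Then $\operatorname{tr}C_n\ge\sum_{j=1}^n\sigma_ja_{j+1}\cdots a_n$. By stationarity, it suffices to show that $Z_0=\infty$ almost surely, where
\[
Z_n=\sum_{j\le n}\sigma_ja_{j+1}\cdots a_n=a_nZ_{n-1}+\sigma_n .
\]
The event $\{Z_0<\infty\}$ is shift invariant. On it,
\[
\frac1n\log\frac{Z_n}{Z_0}=\frac1n\sum_{j=1}^n\log a_j+\frac1n\sum_{j=1}^n\log\Bigl(1+\frac{\sigma_j}{a_jZ_{j-1}}\Bigr).
\]
The first average tends to $2(\lambda-1/\tau)\ge0$, by Theorem~\ref{T:Lambda}. The second has a strictly positive, possibly infinite, limit by the ergodic theorem. So $Z_n\to\infty$ on this event. Since $\{Z_n\}$ is stationary, the event has probability zero.
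\end{proof}

\begin{rem}
The function $p\mapsto\Lambda(p)/p$ increases from $\lambda$ to $\infty$ on $(0,\infty)$. Hence $\alpha$ decreases from $\infty$ to $0$ as $\tau$ runs through $(0,1/\lambda)$. By Theorem~\ref{T:Lambda},
\[
\alpha\sim\frac{2}{\Lambda''(0)}\Bigl(\frac1\tau-\lambda\Bigr),\qquad\tau\uparrow1/\lambda .
\]
This is the linear vanishing of the index at the transition predicted by \citet{BFL00}.
\end{rem}

\section{Forward and backward tail chains}
\label{S:chain}

Let $\lambda\tau<1$. We now describe the whole trajectory around an extreme elongation. Formula \eqref{E:tc} below is the time-change formula of \citet{BaSe09}, with the fluid as an additional coordinate that is not rescaled. The truncation in its proof is the one used by \citet[Section~4]{JS14}.

\begin{thm}
\label{T:chain}
Conditionally on $|R_0|>r$, as $r\to\infty$, the process $(\omega_t,X_t,R_t/|R_0|)_{t\in\RR}$ converges in law, for the topology of locally uniform convergence, to a process $(\omega^*_t,X^*_t,M_t)_{t\in\RR}$ with the following properties.
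\begin{enumerate}[(i)]
\item The law of $(\omega_0^*,X_0^*,M_0)$ is $\mu_\alpha$. For $t\ge0$, the process solves \eqref{E:NS}--\eqref{E:poly} without the term in $\beta$.
\item For every $n\ge0$ and every bounded measurable $F$,
\begin{equation}
\label{E:tc}
\EV F\bigl((\omega^*_{t-n},X^*_{t-n},M_{t-n})_{t\ge0}\bigr)=\EV\Bigl[F\bigl((\omega^*_t,X^*_t,M_t/|M_n|)_{t\ge0}\bigr)\,|M_n|^\alpha\Bigr].
\end{equation}
\item Almost surely, $n^{-1}\log|M_n|\to\lambda-1/\tau$ and $n^{-1}\log|M_{-n}|\to1/\tau-\Lambda'(\alpha)$.
\end{enumerate}
\end{thm}

\begin{proof}
For $t\ge0$ we have $R_t=e^{-t/\tau}J_tR_0+\tilde R_t$, where $\tilde R$ solves \eqref{E:poly} from $\tilde R_0=0$. The paths of $\omega$, $X$, $J$ and $\tilde R$ are continuous functions of $(\omega_0,X_0)$ and of the future noises, which are independent of $(Y_0,R_0)$. Convergence on $[0,\infty)$ and (i) therefore follow from Theorem~\ref{T:tail}. The convergence holds jointly with that of $|R_0|/r$ to an independent Pareto$(\alpha)$ variable $U$.

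Let $F$ be continuous with $0\le F\le1$. Write
\[
F_n=F\bigl((\omega_t,X_t,R_t/|R_n|)_{t\ge0}\bigr),\qquad F_n^*=F\bigl((\omega_t^*,X_t^*,M_t/|M_n|)_{t\ge0}\bigr).
\]
By stationarity, the conditional expectation of $F$ applied to the rescaled process from time $-n$ onwards equals $\EV[F_n\1_{\{|R_n|>r\}}]/\Pr(|R_0|>r)$. Restricting the numerator to $\{|R_0|>\delta r\}$ shows that the lower limit of this ratio is at least
\[
\delta^{-\alpha}\,\EV\bigl[F^*_n\1_{\{\delta U|M_n|>1\}}\bigr]=\EV\bigl[F_n^*\min(|M_n|^\alpha,\delta^{-\alpha})\bigr].
\]
As $\delta\downarrow0$, this increases to $\EV[F_n^*|M_n|^\alpha]$. Now
\[
\EV|M_n|^\alpha=e^{-n\alpha/\tau}\mu_\alpha(P_\alpha^n1)=1 .
\]
So the same bound for $1-F$ gives the matching upper limit. This proves convergence on $[-n,\infty)$ for every $n$, and it proves (ii).

For real $q$, Proposition~\ref{P:PF}(i) gives $\EV|M_n|^q\le Ce^{n(\Lambda(q)-q/\tau)}$. By \eqref{E:tc}, $\EV|M_{-n}|^q=\EV|M_n|^{\alpha-q}$. Markov's inequality for small $|q|$ and the Borel--Cantelli lemma give (iii).
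\end{proof}

\begin{rem}
By (iii), an extreme elongation builds up while the flow stretches at the atypical rate $\Lambda'(\alpha)>1/\tau$. It decays once the flow is back to its typical rate $\lambda$.

By \eqref{E:tc}, the backward sequence $(\omega^*_{-n},X^*_{-n},M_{-n}/|M_{-n}|)_{n\ge0}$ is a Markov chain. Its kernel $P^*$ is defined by
\[
\mu_\alpha(\dd y')\,P^*(y',\dd y)=e^{-\alpha/\tau}\mu_\alpha(\dd y)\,P_\alpha(y,\dd y').
\]
This is the analogue of the adjoint relation of \citet{JS14}.
\end{rem}

\section{Examples}
\label{S:ex}

\begin{ex}
The set $\cZ=\{\pm(1,0),\pm(1,1)\}$ satisfies Condition~\ref{C:Z}. All the results above therefore hold for a fluid driven by four Brownian motions, whatever their amplitudes and whatever the viscosity.

The mean elastic energy of the polymer is proportional to $\EV|R_0|^2$. By Theorem~\ref{T:tail}, it is finite if and only if $\alpha>2$, that is, $\tau<2/\Lambda(2)$. Strict convexity gives $2/\Lambda(2)<1/\lambda$. So for $\tau$ in the nonempty interval $[2/\Lambda(2),1/\lambda)$, the polymer has a stationary law but infinite mean energy.
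\end{ex}

\begin{ex}
\citet{BFL00} express the index through the rate function of the stretching rate. By Theorem~\ref{T:Lambda} and the G\"artner--Ellis theorem, $S_n/n$ satisfies a large deviation principle with rate function $I(s)=\sup_p\{ps-\Lambda(p)\}$. This function is finite on $\RR$ because $\Lambda$ is superlinear. We have $I(s)\ge\alpha(s-1/\tau)$, with equality only at $s=\Lambda'(\alpha)$. Hence
\[
\alpha=\min_{s>1/\tau}\frac{I(s)}{s-1/\tau},
\]
which is their saddle-point value. The minimizer is the stretching rate seen in the past of an extreme elongation in Theorem~\ref{T:chain}.
\end{ex}

\end{document}
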